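\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\Test}{\mathrm{Test}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\sfB}{\mathsf{B}}
\newcommand{\sfD}{\mathsf{D}}
\newcommand{\sfR}{\mathsf{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

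\title[Cones and manifold points on $\RCD$ spaces]{Positive density gives cones and manifold points on collapsed $\RCD$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $(X,d,m)$ be an $\RCD(K,N)$ space of essential dimension $n$, possibly much smaller than $N$. We prove that at each point $x$, either $m(B_r(x))=o(r^n)$ or every tangent cone is a metric cone satisfying $\RCD(0,n)$, and that the Cheeger--Colding stratification holds off the points of the first kind. We also prove an $\epsilon$-regularity theorem for collapsed spaces. It follows that $X$ is a topological manifold on an open dense set whenever the density of $m$ is locally bounded below, in particular whenever $X$ is Ahlfors regular.
\end{abstract}
\maketitle

\section{Introduction}
Cheeger and Colding \cite{CC} established three basic facts about a non-collapsed Ricci limit space. Its tangent cones are metric cones. The set $\calS^k$ of points at which no tangent cone splits off $\R^{k+1}$ has Hausdorff dimension at most $k$. Its regular set lies in an open topological manifold. The same holds for $\RCD(K,N)$ spaces with $m=\calH^N$ \cite{DG2,KM}. All three facts come from the Bishop--Gromov inequality, whose exponent $N$ is then the true dimension.

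A general $\RCD(K,N)$ space also has a true dimension. Mondino and Naber \cite{MN} showed that almost every point belongs to a regular set $\calR_k$, and Kitabeppu \cite{Kit} showed that the highest nonempty one has positive measure. By Bru\`e and Semola \cite{BS}, following Colding and Naber \cite{CoN} for Ricci limits, a single $\calR_n$ has full measure. The integer $n$ is the \emph{essential dimension}, and the \emph{density}
\[
\theta(x):=\lim_{r\to0}\frac{m(B_r(x))}{\omega_nr^n}\in(0,\infty)
\]
exists almost everywhere. When $n<N$, however, the non-collapsed theory breaks down. Pan and Wei \cite{PW} found limits with $n=2$ and $\dim_H\calS^0>2$. Bru\`e and Deng \cite{BD} proved that $X$ is a surface if $n=2$, but for each $n\geq3$ there are limits in which no open set is a manifold, due to Hupp, Naber and Wang \cite{HNW} and Zhou \cite{Z1,Z2}. These answer Naber's problem \cite{Nab} negatively and leave the following.

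\begin{quest}\label{q}
Under which condition on $m$ does the non-collapsed theory hold with $n$ in place of $N$?
\end{quest}

If $\theta$ is constant, Brena and Gennaioli \cite{BG} recently proved that $X$ is $\RCD(K,n)$, so the theory applies. We show that its failure always requires the density to degenerate. Below, $(X,d,m)$ is an $\RCD(K,N)$ space with $N<\infty$, full support and essential dimension $n\geq2$; for $n=1$ see \cite{KL}. Put
\[
X^+:=\Big\{x\in X\;;\;\limsup_{r\to0}r^{-n}m(B_r(x))>0\Big\},
\]
and let $\calM$ be the open set of points having a neighborhood homeomorphic to $\R^n$.

\begin{thm}[Theorems \ref{thm:cone} and \ref{thm:strat}]\label{A}
Let $x\in X^+$. Every tangent cone $(Y,d_Y,m_Y,y)$ at $x$ is an $\RCD(0,n)$ space and a metric cone with vertex $y$, and $m_Y(B_r(y))=cr^n$. If $\liminf_{r\to0}r^{-n}m(B_r(x))>0$, then $m_Y$ is a multiple of $\calH^n$. Moreover $\dim_H(\calS^k\cap X^+)\leq k$ for every $k$.
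\end{thm}

\begin{thm}[Theorem \ref{thm:mfd}]\label{B}
If $\theta\geq c>0$ almost everywhere on an open set $U$, then $m$ is locally Ahlfors $n$-regular on $U$ and $\calM\cap U$ is dense in $U$. Without any assumption, $X^+\setminus\calM$ is meager.
\end{thm}

Thus an Ahlfors regular $\RCD(K,N)$ space is a manifold on an open dense set, and on every nowhere-manifold limit $m(B_r(x))=o(r^n)$ at a generic point. Theorem \ref{B} rests on an $\epsilon$-regularity theorem (Theorem \ref{thm:eps}): closeness to $\R^n$ passes to all smaller balls if $\log\theta$ has small oscillation. For a continuous density we recover all three facts.

\begin{thm}[Corollary \ref{cor:cont}]\label{C}
Suppose that $\theta$ has a positive continuous representative. Then $\calR_n=X\setminus\calS^{n-1}\subset\calM$ and $\dim_H\calS^k\leq k$ for all $k$. Every point of $\calS^{n-1}\setminus\calS^{n-2}$ has a Euclidean half-space as a tangent cone.
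\end{thm}

\begin{rem}
The closest earlier work is that of Ren \cite{Ren}, who proved that all regular points of a Ricci limit have the same dimension. He introduced a $W$-entropy corrected by the heat average of $\log\theta$, proved the identity \eqref{ren} behind its monotonicity, and left cone rigidity under collapse as a further problem. We use his identity, and Proposition \ref{prop:mono} is his monotonicity with the Ricci term retained. We combine it with an opposite inequality (Proposition \ref{prop:sub}), a static form of Bamler's heat inequality for the Nash entropy \cite{Bam}; see also \cite{ChK,Koi}. The key new step is Lemma \ref{lem:var}: the retained Ricci term forces the weight to vanish in \emph{all} directions, so that the dimension bound of a blow-up drops from $N$ to $n$.
\end{rem}

\begin{rem}
We do not decide whether $\calM$ has full measure in $U$ in Theorem \ref{B}, and we make no claim about tangent cones at points of zero density.
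\end{rem}

\section{Preliminaries}
After rescaling and increasing $N$, we assume that $X$ is $\RCD(-\kappa,N)$ with $0\leq\kappa\leq1$ and $N>n$. Integrals are taken with respect to $m$ unless indicated otherwise.

\subsection{Regular sets and the density}
Let $\calR_n^*$ be the set of $x\in\calR_n$ at which $\theta(x)$ exists in $(0,\infty)$. It has full measure and $m=\theta\,\calH^n$ on it \cite{AHT,BS}. We write $\ell:=\log\theta$. We use the following results.
\begin{enumerate}
\item[(a)] An $\RCD(0,n)$ space with $m(B_r(y))=cr^n$ for all $r$ is a metric cone with vertex $y$ \cite{DG1}.
\item[(b)] On an $\RCD(0,n)$ space of essential dimension $n$, the measure is a multiple of $\calH^n$ \cite{BGHZ}.
\item[(c)] There is $\delta(n)>0$ such that if $d_{GH}(B_r(x),B_r(0^n))\leq\delta(n)r$ for all $x\in B_1(o)$ and $r\leq1$, then $o$ has a neighborhood bi-H\"older homeomorphic to an open subset of $\R^n$ \cite[Appendix 1]{CC}.
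\end{enumerate}

\subsection{Second order calculus}
We follow \cite{Gig}. Let $\Test(X)$ consist of the bounded Lipschitz $f\in D(\Delta)$ with $\Delta f\in W^{1,2}\cap L^\infty$. The tangent module has rank $n$, and $\mathsf g$ is its metric tensor. Put
\[
\sfD f:=\tr\Hess f-\Delta f.
\]
This operator is local and obeys the first order chain rule $\sfD\beta(f)=\beta'(f)\sfD f$.

\begin{thm}[{\cite[Theorem 1.2]{Ren}}]
We have $\ell\in L^2_{loc}(m)$. For $f\in\Test(X)$ and compactly supported Lipschitz $\phi$,
\begin{equation}\label{ren}
\int\phi\,\sfD f=\int\ell\,\big(\phi\Delta f+\la\nabla\phi,\nabla f\ra\big).
\end{equation}
\end{thm}

For $f,g\in\Test(X)$ and bounded Lipschitz $\phi$, define
\begin{align*}
\sfB(f,g;\phi)&:=\int-\Hess f(\nabla g,\nabla\phi)+\Delta f\,\big(\phi\Delta g+\la\nabla\phi,\nabla g\ra\big),\\
\sfR(f,g;\phi)&:=\sfB(f,g;\phi)-\int\phi\,\big(\la\Hess f,\Hess g\ra-\kappa\la\nabla f,\nabla g\ra\big).
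\end{align*}
Both are symmetric in $f,g$. Indeed, for $\phi\in\Test(X)$,
\[
\int\Delta f\la\nabla\phi,\nabla g\ra=-\int\Hess\phi(\nabla f,\nabla g)+\Hess g(\nabla f,\nabla\phi);
\]
subtract the same formula with $f,g$ exchanged, and pass to general $\phi$ by approximation. We abbreviate $\sfB(f;\phi)=\sfB(f,f;\phi)$, which is the integral of $\phi$ against the measure $\Gamma_2(f)$, and likewise for $\sfR$. Han's Bochner inequality \cite{Han} states that
\begin{equation}\label{han}
\sfR(f;\phi)\geq\frac1{N-n}\int\phi\,(\sfD f)^2\qquad\text{for }\phi\geq0.
\end{equation}
Hence $\sfR(f;\phi)$ is monotone in $\phi$, and $\sfR(\cdot,\cdot;\phi)$ satisfies the Cauchy--Schwarz inequality when $\phi\geq0$. Taking $\phi=1$ gives
\begin{equation}\label{total}
\|\Hess f\|_2^2+\sfR(f;1)=\|\Delta f\|_2^2+\kappa\|\nabla f\|_2^2.
\end{equation}
For compactly supported $\phi$, these forms make sense for functions that agree with test functions near $\supp\phi$.

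\subsection{The heat kernel and convergence results}
Let $P_t$ be the heat flow and $p_t$ its kernel. For $0<a<1$ and $t\leq T$, with $C=C(N,a,T)$,
\begin{equation}\label{gauss}
p_t(x,y)\geq\frac{e^{-d(x,y)^2/(4-a)t}}{C\,m(B_{\sqrt t}(x))},\qquad
p_t+\sqrt t\,|\nabla p_t|+t|\Delta p_t|\leq\frac{Ce^{-d(x,y)^2/(4+a)t}}{m(B_{\sqrt t}(x))}
\end{equation}
\cite{JLZ}; the bound on $\Delta p_t=\partial_tp_t$ follows from the one on $p_t$ by analyticity. In particular $p_t(x,\cdot)\in\Test(X)$. For fixed $x$, write $p=p_t(x,\cdot)$, $u=-\log p$, and
\[
\calN_t(x):=-\int p\log p-\frac n2\log(4\pi et),\qquad I_x(t):=\int|\nabla u|^2p=\int p\,\Delta u.
\]
The Nash entropy $\calN_t(x)$ is continuous in $(t,x)$ and locally absolutely continuous in $t$, with $\partial_t\calN_t=I_x-n/2t$. By \eqref{gauss}, for $t\leq1$,
\begin{equation}\label{nash}
\big|\calN_t(x)-\log\big(t^{-n/2}m(B_{\sqrt t}(x))\big)\big|\leq C(N),\qquad tI_x(t)\leq C(N).
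\end{equation}
On $(X,d/r,m/r^n)$ the entropy at time $t$ is $\calN_{r^2t}$, and on $(\R^n,c\calL^n)$ it is $\log c$.

Under pointed measured Gromov--Hausdorff convergence, heat kernels converge locally uniformly \cite{AHT}, and so does $\calN$ by \eqref{gauss}. Hence $\calN_t(x)\to\ell(x)$ as $t\to0$ for $x\in\calR_n^*$. If $f$ is Lipschitz with bounded support in a space realizing the convergence, then $P_tf$ and $\Delta P_tf$ converge locally uniformly and strongly in $W^{1,2}$. Inner products of gradients of strongly convergent sequences converge strongly in $L^1$ \cite{GMS,AH}.

\section{The entropy and the density}
Fix $o\in X$ and a cut-off function $0\leq\chi\leq1$, equal to $1$ on $B_3(o)$ and supported in $B_4(o)$, with $|\nabla\chi|+|\Delta\chi|\leq C(N)$ \cite{MN}. For $x\in B_2(o)$ and $0<t\leq1$, define
\[
A_x(t):=P_t(\chi\ell)(x),\qquad W_x(t):=\calN_t(x)+tI_x(t)-\frac n2,\qquad F_x:=W_x-2A_x.
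\]
Note that $W_x=\partial_t(t\calN_t(x))$. Put $H:=\Hess u-\mathsf g/2t$ and
\[
\Lambda_x(t):=\int|H|^2p+\rho_x(t),\qquad\rho_x(t):=\sup_\eta\sfR(u;\eta p),
\]
where $\eta$ ranges over compactly supported Lipschitz functions with values in $[0,1]$. By \eqref{han},
\begin{equation}\label{Du}
\int(\sfD u)^2p\leq(N-n)\Lambda_x(t).
\end{equation}
Finally, with $C(N)$ sufficiently large, set
\[
L:=C(N)\Big(1+|\log m(B_4(o))|+\frac1{m(B_4(o))}\int_{B_4(o)}|\ell|\Big).
\]

\begin{prop}[cf.\ \cite{Ren}]\label{prop:mono}
For $x\in B_2(o)$ and $0<s<t\leq1$,
\[
F_x(t)+\int_s^t\tau\Lambda_x(\tau)\,d\tau\leq F_x(s)+L(t-s).
\]
\end{prop}

\begin{proof}
\underline{Step 1: The Fisher information.}
For $\epsilon>0$ let $q=p+\epsilon$, $v=\log(q/\epsilon)\in\Test(X)$ and $I_\epsilon=\int q|\nabla v|^2=-\int v\Delta p$. Since $\Delta p=q(\Delta v+|\nabla v|^2)$,
\[
I_\epsilon'=-\int\Delta p\,(2\Delta v+|\nabla v|^2)=-2\sfB(v;q).
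\]
As $q\geq\eta p$, we get $-\frac12I_\epsilon'+\kappa I_\epsilon\geq\int\eta p|\Hess v|^2+\sfR(v;\eta p)$. Integrate in time and let $\epsilon\to0$. Then $I_\epsilon\uparrow I_x$, and on $\supp\eta$ the gradient, Hessian and Laplacian of $-v$ converge to those of $u$ in $L^2$. Letting $\eta\uparrow1$, we obtain for all $s<t$
\[
I_x(t)+2\int_s^t\Big(\int|\Hess u|^2p+\rho_x\Big)d\tau\leq I_x(s)+2\kappa\int_s^tI_x\,d\tau.
\]

\underline{Step 2: Completing the square.}
Since $p\,\sfD u=-\sfD p$, we have $I_x=\int p\tr\Hess u+\int\sfD p$. Together with Step 1 and $\partial_t\calN_t=I_x-n/2t$, this gives
\[
W_x(t)-W_x(s)\leq\int_s^t\Big(-2\tau\Lambda_x+2\int\sfD p+2\kappa\tau I_x\Big)d\tau.
\]
By \eqref{ren},
\[
\int\sfD p=A_x'(\tau)+\int\ell\,\la\nabla\chi,\nabla p\ra+\int(1-\chi)\sfD p.
\]
The last two integrands live at distance at least $1$ from $x$. By \eqref{gauss} the middle term is at most $L/4$, and $\int(1-\chi)p\leq C\tau$. So \eqref{Du} yields $2|\int(1-\chi)\sfD p|\leq\tau\Lambda_x+C$. Now use \eqref{nash} for the term $2\kappa\tau I_x$.
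\end{proof}

Hence $Q(x):=\lim_{t\to0}F_x(t)\in(-\infty,\infty]$ exists. The average
\begin{equation}\label{Fbar}
\bar F_x(t):=\frac2t\int_{t/2}^tF_x\,d\tau=2\calN_t(x)-\calN_{t/2}(x)-\frac4t\int_{t/2}^tA_x\,d\tau
\end{equation}
is continuous and bounded in $x\in B_2(o)$, and $Q(x)=\sup_t\big(\bar F_x(t)-\frac34Lt\big)$. Thus $Q$ is lower semicontinuous. If $x\in\calR_n^*$ is a Lebesgue point of $\ell$, then $\calN_t(x)$ and $A_x(t)$ both tend to $\ell(x)$, so
\begin{equation}\label{Ql}
Q=-\ell\quad\text{almost everywhere on }B_2(o).
\end{equation}
In particular $\ell$ is essentially bounded above on $B_2(o)$, and hence on every bounded set.

Since $t\calN_t\to0$ by \eqref{nash}, the entropy $\calN_t(x)$ is the average of $W_x=F_x+2A_x$ over $(0,t)$. Proposition \ref{prop:mono} therefore has two consequences. First,
\begin{equation}\label{lower}
\calN_s(x)\geq\bar F_x(t)-Lt+2\inf A_x\qquad(x\in B_2(o),\ 2s\leq t\leq1).
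\end{equation}
Second, $F_x\leq Q(x)+L$. Covering by finitely many balls, we find on each bounded set a constant $C'$ with
\begin{equation}\label{dom}
\calN_t\leq C'-\ell\quad\text{almost everywhere, for all }t\leq1.
\end{equation}

\begin{prop}\label{prop:sub}
For $x\in B_2(o)$ and $t\leq1$, we have $\calN_t(x)\leq A_x(t)+Lt$.
\end{prop}

\begin{proof}
\underline{Step 1: The rank bounds the Fisher information in the base point.}
Let $J_s(y):=\int|\nabla_yp_s(y,z)|^2p_s(y,z)^{-1}dm(z)$, and let $e_1,\dots,e_n$ be a measurable orthonormal frame. The reverse Poincar\'e inequality \cite{AGS} gives $|\nabla P_sf|^2\leq(\frac1{2s}+\kappa)P_s(f^2)$. Thus for almost every $y$ and all $f$ in a countable dense family of compactly supported Lipschitz functions,
\[
\Big(\int f(z)\la\nabla_yp_s(y,z),e_a\ra\,dm(z)\Big)^2\leq\Big(\frac1{2s}+\kappa\Big)\int f(z)^2p_s(y,z)\,dm(z).
\]
By duality in $L^2(p_s(y,\cdot)m)$ and summation over $a$, we get $J_s\leq n/2s+n\kappa$.

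\underline{Step 2: A local maximum principle.}
Let $\zeta_s=\chi\,p_{t-s}(x,\cdot)$ and $h_s=(\partial_s+\Delta)\zeta_s=p_{t-s}\Delta\chi+2\la\nabla\chi,\nabla p_{t-s}\ra$. For each $z$, the function $p_s=p_s(\cdot,z)$ satisfies $(\partial_s-\Delta)(p_s\log p_s)=-|\nabla p_s|^2/p_s$. Test this with $\zeta_s$ and integrate in $z$, as \eqref{gauss} allows:
\[
\frac d{ds}\int\zeta_s\calN_s=\int h_s\calN_s+\int\zeta_s\Big(J_s-\frac n{2s}\Big)\leq\int h_s\calN_s+n.
\]
By \eqref{gauss}, $\int|h_s|\leq Ct$. By \eqref{nash} and the Bishop--Gromov inequality,
\[
|\calN_s|\leq|\log m(B_4(o))|+C(1+|\log s|)\quad\text{on }B_4(o).
\]
Integrating from $s$ to $t$ gives $\calN_t(x)\leq\int\zeta_s\calN_s+Lt$. Let $s\to0$. Since $\calN_s\to\ell$ almost everywhere, \eqref{dom} and Fatou's lemma finish the proof.
\end{proof}

As $\ell$ is locally bounded above, Proposition \ref{prop:sub} and \eqref{nash} give a constant $C'$ with
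\begin{equation}\label{upper}
m(B_r(x))\leq C'r^n\qquad(x\in B_2(o),\ r\leq1).
\end{equation}

\begin{cor}\label{cor:fin}
If $x\in X^+\cap B_2(o)$, then $Q(x)<\infty$ and $\int_0^1\tau\Lambda_x\,d\tau<\infty$.
\end{cor}

\begin{proof}
Insert $A_x\geq\calN(x)-L$ into \eqref{Fbar}. By \eqref{nash} and doubling,
\[
\bar F_x(t)\leq-\log\big(t^{-n/2}m(B_{\sqrt t}(x))\big)+C+2L.
\]
The right side stays bounded above along a sequence $t\to0$, so $Q(x)<\infty$. Now apply Proposition \ref{prop:mono}.
\end{proof}

\section{Tangent cones at a point of positive density}
In the next definition and the two lemmas after it, $(X_i,d_i,m_i,x_i)$ are $\RCD(-\kappa_i,N)$ spaces of essential dimension $n$ with $\kappa_i\to0$, converging to $(Y,d_Y,m_Y,y)$.

\begin{defn}
The sequence is \emph{asymptotically unweighted} if $\int\phi_i\,\sfD g_i\,dm_i\to0$ whenever $g_i\in\Test(X_i)$ have $\|\nabla g_i\|_2+\|\Delta g_i\|_2$ bounded, and $\phi_i$ are uniformly bounded, uniformly Lipschitz and supported in $B_R(x_i)$ for a fixed $R$.
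\end{defn}

\begin{lem}\label{lem:rcd}
If the sequence is asymptotically unweighted, then $Y$ is $\RCD(0,n)$.
\end{lem}

\begin{proof}
Let $f$ and $\phi\geq0$ be Lipschitz with bounded support in a space realizing the convergence. For $s,\tau>0$, let $f_i=P_\tau f$ and $\phi_i=P_s\phi$, computed on $X_i$. Since $|\Hess f_i|^2\geq(\Delta f_i+\sfD f_i)^2/n$,
\[
\sfB(f_i;\phi_i)\geq\frac1n\int\phi_i(\Delta f_i)^2+\frac2n\int\phi_i\Delta f_i\,\sfD f_i-\kappa_i\int\phi_i|\nabla f_i|^2.
\]
By \eqref{gauss}, the functions $\phi_i\Delta f_i$ are uniformly bounded, uniformly Lipschitz and have uniformly small $L^2$ tails. By \eqref{total}, $\sfD f_i$ is bounded in $L^2$. So the middle term tends to $0$. The left side equals $\int\frac12\Delta\phi_i|\nabla f_i|^2-\phi_i\la\nabla f_i,\nabla\Delta f_i\ra$ and passes to the limit. Therefore on $Y$, with $\tau=t-s$,
\[
\frac d{ds}\int P_s\phi\,|\nabla P_{t-s}f|^2\geq\frac2n\int P_s\phi\,(\Delta P_{t-s}f)^2\geq\frac2n\int\phi\,(\Delta P_tf)^2.
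\]
Thus $|\nabla P_tf|^2+\frac{2t}n(\Delta P_tf)^2\leq P_t|\nabla f|^2$, and this extends to $f\in W^{1,2}$ by density. As $Y$ is $\RCD(0,N)$, this Bakry--Ledoux estimate is equivalent to $\RCD(0,n)$ \cite{EKS}.
\end{proof}

\begin{lem}\label{lem:var}
If $\Lambda_{x_i}(t_i)\to0$ for some $t_i\in[1,2]$, then the sequence is asymptotically unweighted.
\end{lem}

\begin{proof}
We drop the index $i$ and may assume $\phi\geq0$. On $B_{R+1}(x)$ the kernel $p$ is uniformly bounded above and below, and $|\nabla u|$ is uniformly bounded. Hence $\sfR(u;\phi)\to0$, and by \eqref{Du} both $H$ and $\sfD u$ tend to $0$ in $L^2(B_R(x))$. By \eqref{total}, $\|\Hess g\|_2$ and $\sfR(g;\phi)$ are bounded. The Cauchy--Schwarz inequality gives $\sfR(u,g;\phi)\to0$.

On the other hand, substitute
\[
\Hess u=\frac{\mathsf g}{2t}+H,\qquad\Delta u=\frac n{2t}+\tr H-\sfD u
\]
into the definition of $\sfR(u,g;\phi)$. The terms containing $H$, $\sfD u$ or $\kappa$ tend to $0$. What remains is
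\[
\frac1{2t}\int\Big(-\la\nabla g,\nabla\phi\ra+n\big(\phi\Delta g+\la\nabla\phi,\nabla g\ra\big)-\phi\tr\Hess g\Big)=-\frac1{2t}\int\phi\,\sfD g.\qedhere
\]
\end{proof}

The next lemma is a case of the entropy rigidity of Kuwada and Li \cite{KuL}. We include the short argument.

\begin{lem}\label{lem:cone}
Let $Y$ be $\RCD(0,n)$, and suppose that $\calN_t(y)$, defined with this $n$, is independent of $t$. Then $m_Y(B_r(y))=cr^n$ and $Y$ is a metric cone with vertex $y$.
\end{lem}

\begin{proof}
The Li--Yau inequality \cite{Jia} reads $\Delta u\leq n/2t$, while $\int p\,\Delta u=I_y=n/2t$ for almost every $t$. Hence $\Delta(4tu)=2n$ for those $t$. By \eqref{gauss}, $4tu\to d_y^2:=d_Y(y,\cdot)^2$ locally uniformly as $t\to0$. So $\int\la\nabla d_y^2,\nabla\phi\ra=-2n\int\phi$ for compactly supported test functions $\phi$, and by density for compactly supported Lipschitz ones. Taking $\phi$ to be a function of $d_y$ shows that $V(r)=m_Y(B_r(y))$ solves $rV'=nV$. Apply (a).
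\end{proof}

\begin{thm}\label{thm:cone}
Every tangent cone $(Y,d_Y,m_Y,y)$ at $x\in X^+$ is an $\RCD(0,n)$ metric cone with vertex $y$, and $m_Y(B_r(y))=cr^n$. If $\liminf_{r\to0}r^{-n}m(B_r(x))>0$, then $m_Y$ is a multiple of $\calH^n$.
\end{thm}

\begin{proof}
Take $o=x$, and let $X_i=(X,d/r_i)$, with normalized measures, converge to $Y$. On $X_i$ we have $\Lambda^i(t)=r_i^4\Lambda_x(r_i^2t)$. So Corollary \ref{cor:fin} gives $\int_a^b\Lambda^i\,dt\to0$ for all $0<a<b$. By Lemmas \ref{lem:var} and \ref{lem:rcd}, $Y$ is $\RCD(0,n)$. Moreover,
\[
|\partial_t\calN_t^i|=\Big|\int(\tr H-\sfD u)\,p\Big|\leq C(N)\sqrt{\Lambda^i(t)}.
\]
Hence $\calN_t(y)$ is constant, and Lemma \ref{lem:cone} applies.

If the lower density at $x$ is positive, then \eqref{upper} gives $m_Y(B_r(z))\leq Cr^n$ for all $z\in Y$ and $r>0$. So the essential dimension of $Y$ is at least $n$, hence equal to $n$, and (b) applies.
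\end{proof}

\begin{thm}\label{thm:strat}
$\dim_H(\calS^k\cap X^+)\leq k$.
\end{thm}

\begin{proof}
We use the covering argument of \cite{CC,ChN}. Write $X_{x,r}=(X,d/r,x)$ and metrize pointed Gromov--Hausdorff convergence. Among pointed $\RCD(0,N)$ spaces, let $\mathcal C$ be the metric cones pointed at a vertex, and $\mathcal E$ the spaces splitting off $\R^{k+1}$. Both classes are compact. By the splitting theorem \cite{Gsp}, the vertices of a cone in $\mathcal C\setminus\mathcal E$ form a Euclidean factor of dimension at most $k$.

By compactness, there is $C_k$ such that for all $\eta,\lambda\in(0,1)$ there is $\delta>0$ with the following property. Suppose $r\leq\delta$ and $X_{x,r}$ is $\eta$-far from $\mathcal E$. Then the points $z\in\bar B_r(x)$ for which $X_{z,r}$ is $\delta$-close to $\mathcal C$ are covered by $C_k\lambda^{-k}$ sets of diameter at most $\lambda r$.

Given $s>k$, fix $\lambda$ with $C_k\lambda^{s-k}\leq1/2$. Let $E_{\eta,j}$ be the set of $x$ such that, for all $r\leq1/j$, the space $X_{x,r}$ is $\eta$-far from $\mathcal E$ and $\delta(\eta,\lambda)$-close to $\mathcal C$. Iterating the covering property gives $\calH^s(E_{\eta,j})=0$. By Theorem \ref{thm:cone}, countably many such sets cover $\calS^k\cap X^+$.
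\end{proof}

\section{The existence of manifold points}
We first need a lower bound for the Hausdorff measure of the regular set of an almost Euclidean ball. The argument is in the spirit of Allard's strong constancy lemma \cite{All}; compare \cite{DR}.

\begin{lem}\label{lem:vol}
Let $X_i$ be $\RCD(-\kappa_i,N)$ spaces of essential dimension $n$ with $\kappa_i\to0$ and $(X_i,o_i)\to(\R^n,0)$. Then $\liminf_i\calH^n(\calR_n^*\cap B_1(o_i))\geq\omega_n$.
\end{lem}

\begin{proof}
By the splitting theorem we may normalize so that $m_i\to\calL^n$. There are harmonic maps $v_i:B_2(o_i)\to\R^n$ converging uniformly to the identity, such that $\la\nabla v_i^a,\nabla v_i^b\ra-\delta_{ab}\to0$ in $L^1$ and the Lipschitz constants on $B_1(o_i)$ tend to $1$ \cite{BPS,BNS}. Fix $r<1$. Take cut-off functions $\eta_i$ equal to $1$ on $B_r(o_i)$, supported in $B_1(o_i)$, with uniformly bounded gradient and Laplacian. Along a subsequence they converge to some $\eta$. Let $\nu_i$, $\sigma_i$, $T_i^{ab}$ be the push-forwards under $v_i$ of
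\[
\eta_im_i,\qquad(\Delta\eta_i)m_i,\qquad\eta_i\big(\delta_{ab}-\la\nabla v_i^a,\nabla v_i^b\ra\big)m_i.
\]
The chain rule gives $\Delta\nu_i=\sigma_i+\partial_a\partial_bT_i^{ab}$ on $\R^n$. With $G$ the fundamental solution of $\Delta$,
\[
\nu_i=G*\sigma_i+\partial_a\partial_bG*T_i^{ab}.
\]
Here $\nu_i\to\eta\calL^n$ weakly and $\|T_i\|\to0$. The $\sigma_i$ have bounded mass and support, so $G*\sigma_i$ is precompact in $L^1_{loc}$, and it converges to $\eta$.

Let $w_i$ be the density of the absolutely continuous part of $\nu_i$. Mollify, apply the Calder\'on--Zygmund weak $(1,1)$ estimate, and remove the mollification by Fatou's lemma. This gives
\[
\calL^n(\{|w_i-G*\sigma_i|>\lambda\})\leq C\|T_i\|/\lambda\qquad(\lambda>0).
\]
Hence $w_i\to1$ in measure on $B_r(0)$. But $\nu_i$ is concentrated on $v_i(\calR_n^*\cap B_1(o_i))$, so this set has measure at least $\omega_nr^n-o(1)$. Use the Lipschitz bound and let $r\to1$.
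\end{proof}

\begin{thm}\label{thm:eps}
For every $\delta>0$ there is $\epsilon=\epsilon(\delta,N)>0$ with the following property. Let $X$ be $\RCD(-\epsilon,N)$ of essential dimension $n$. Suppose that $B_{1/\epsilon}(o)$ is $\epsilon$-close to $B_{1/\epsilon}(0^n)$ in the pointed Gromov--Hausdorff sense, and that the essential oscillation of $\log\theta$ on $B_4(o)$ is at most $\epsilon$. Then
\[
d_{GH}(B_r(x),B_r(0^n))\leq\delta r\qquad\text{for all }x\in B_1(o),\ r\leq1.
\]
\end{thm}

\begin{proof}
Otherwise there are counterexamples $X_i,o_i,x_i,r_i$ with $\epsilon_i\to0$ and fixed $n$. Necessarily $r_i\to0$. Multiply $m_i$ by a constant so that $|\ell_i|\leq\epsilon_i$ on $B_4(o_i)$. Then $|A_x|\leq\epsilon_i$ for $x\in B_2(o_i)$.

\underline{Step 1: The measures converge to $\calL^n$.}
Let $c_i=m_i(B_1(o_i))/\omega_n$, so that $m_i/c_i\to\calL^n$. By Lemma \ref{lem:vol}, $\liminf c_i\geq1$. For each fixed $t\leq1$, Proposition \ref{prop:sub} gives
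\[
\log c_i+o(1)=\calN_t(o_i)\leq\epsilon_i+Ct(1+|\log c_i|).
\]
Taking $t$ arbitrarily small shows that $c_i\to1$. In particular, the constants $L$ of the spaces $X_i$ have a common bound, which we again denote by $L$.

\underline{Step 2: The entropy is small at all small scales.}
Fix $t\leq1$. By Step 1 and \eqref{Fbar}, $\bar F_x(t)\to0$ uniformly for $x\in B_2(o_i)$. By \eqref{lower} and Proposition \ref{prop:sub},
\[
-Lt-o(1)\leq\calN_s(x)\leq Lt+o(1),
\]
uniformly for $x\in B_2(o_i)$ and $s\leq t/2$.

\underline{Step 3: Blow-up.}
By Step 2 and \eqref{nash}, a subsequence of $(X_i,d_i/r_i,m_i/r_i^n,x_i)$ converges to a space $Y$. Since $t$ was arbitrary in Step 2, $\calN_s(z)=0$ for all $z\in Y$ and $s>0$. The rescaling does not change $\ell_i$, which tends to $0$ uniformly on bounded sets. So the sequence is asymptotically unweighted by \eqref{ren}, and $Y$ is $\RCD(0,n)$ by Lemma \ref{lem:rcd}.

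By Lemma \ref{lem:cone}, $Y$ is a metric cone with volume growth $r^n$ at every one of its points. Choose a regular point. Then $Y$ is isometric to its tangent cone there, a Euclidean space, whose dimension is $n$ by the volume growth. This contradicts the choice of $x_i$ and $r_i$.
\end{proof}

\begin{thm}\label{thm:mfd}
\begin{enumerate}
\item If $\theta\geq c>0$ almost everywhere on an open set $U$, then $m$ is locally Ahlfors $n$-regular on $U$, and $\calM\cap U$ is dense in $U$.
\item The set $X^+\setminus\calM$ is meager in $X$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Let $o\in U$ and rescale so that $B_4(o)\subset U$. Then $A_x$ is bounded below, uniformly for $x\in B_2(o)$. So \eqref{lower} with $t=1$ and \eqref{nash} give $m(B_r(x))\geq c'r^n$ for $x\in B_2(o)$ and $r\leq1$. The upper bound is \eqref{upper}.

Let $\epsilon=\epsilon(\delta(n),N)$, and let $B\subset B_2(o)$ be any ball. The essential infimum $b$ of $\ell$ on $B$ is finite. By \eqref{Ql} we can choose $x\in B\cap\calR_n$ with $-Q(x)<b+\epsilon$. Since $Q$ is lower semicontinuous, $b\leq\ell\leq b+\epsilon$ almost everywhere near $x$. As $x\in\calR_n$, Theorem \ref{thm:eps} applies to $(X,d/r,x)$ for small $r$. By (c), $x\in\calM$.

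(2) It suffices to work in a ball $B_2(o)$. By Corollary \ref{cor:fin}, $X^+\cap B_2(o)$ is covered by the relatively closed sets $Z_j=\{Q\leq j\}$, $j\in\mathbb N$. On the interior of $Z_j$ we have $\theta\geq e^{-j}$ almost everywhere, by \eqref{Ql}. By (1), the open set $\calM$ is dense in that interior. Hence $Z_j\setminus\calM$ is nowhere dense.
\end{proof}

\begin{cor}\label{cor:cont}
If $\theta$ has a positive continuous representative, then $\calR_n=X\setminus\calS^{n-1}\subset\calM$ and $\dim_H\calS^k\leq k$ for all $k$. Every point of $\calS^{n-1}\setminus\calS^{n-2}$ has a Euclidean half-space as a tangent cone.
\end{cor}

\begin{proof}
By Theorem \ref{thm:mfd}, the lower density is positive everywhere. So Theorem \ref{thm:strat} gives the dimension bounds, and by Theorem \ref{thm:cone} all tangent cones are non-collapsed $\RCD(0,n)$ cones. Such a cone is $\R^n$ if it splits off $\R^n$. It is $\R^n$ or a half-space if it splits off $\R^{n-1}$.

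If $x\notin\calS^{n-1}$, one tangent cone at $x$ is therefore $\R^n$. By the continuity of $\theta$, Theorem \ref{thm:eps} applies at suitable small scales for every $\delta>0$. Hence $x\in\calR_n$, and $x\in\calM$ by (c).
\end{proof}

\end{document}
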